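\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[vlined,linesnumbered,ruled]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1~~}}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\polylog}{polylog}

\title{\Large\bf Optimal Separators for Minor-Free Graphs in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $n$-vertex graph with no $K_h$ minor has a balanced vertex separator of size $O(h\sqrt n)$, with an absolute constant. This bound was conjectured by Alon, Seymour and Thomas in 1990, and it is tight. We also give a Las Vegas algorithm that finds such a separator in expected time $h^{O(1)}n\polylog(n)$. More generally, a graph with vertex weights $w$ that excludes a minor with $h$ vertices and $e$ edges has a balanced separator of weight $O(\sqrt{e\log(2h^2/e)}\,\|w\|_2)$, which can be found in polynomial time.

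The proof rests on a new bound for Steiner trees. In a graph of vertex expansion $1/L$, any $h$ sets that each hold a $1/h$ fraction of the vertices are met by a single tree with $O(hL)$ vertices. We build this tree by repeatedly merging smaller trees, which are paired up using the Lipschitz envelope of a random linear function.
\end{abstract}

\section{Introduction}

Divide-and-conquer algorithms on graphs depend on small separators. A \textbf{balanced separator} of a graph $G=(V,E)$ with $n$ vertices and $m$ edges is a set $X\subseteq V$ such that each component of $G-X$ has at most $n/2$ vertices. The components can then be grouped into two sides of at most $2n/3$ vertices each.

Planar graphs have balanced separators of size $O(\sqrt n)$~\cite{LT}, and graphs of genus $g$ have balanced separators of size $O(\sqrt{gn})$~\cite{GHT}. Both bounds are tight. For graphs with no $K_h$ minor, Alon, Seymour and Thomas~\cite{AST} proved the bound $O(h^{3/2}\sqrt n)$ and conjectured that the truth is $O(h\sqrt n)$. Since $K_h$ has genus $\Theta(h^2)$, the conjecture contains the genus theorem as a special case. For the same reason, no better bound is possible when $h\ge5$ and $n\ge h^2$.

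Kawarabayashi and Reed~\cite{KR} obtained the conjectured bound when $n$ is extremely large in terms of $h$. The running time of their algorithm has a tower-type dependence on $h$. This was one motivation for the fast pseudo-approximation algorithms of Kolmogorov and Spalding-Jamieson~\cite{KS}, which lose a factor $O(\sqrt{\log h})$ on $K_h$-minor-free graphs. To our knowledge, the best bound valid for all $h$ and $n$ is $O(h\sqrt{n\log h})$, due to Le~\cite{Le}.

Our main result proves the conjecture, with a fast algorithm.

\begin{theorem}\label{thm:main}
For all $h$ and $n$, every $K_h$-minor-free graph with $n$ vertices has a balanced separator of size $O(h\sqrt n)$. A Las Vegas algorithm finds one in expected time $h^{O(1)}n\polylog(n)$.
\end{theorem}

Throughout the paper, all hidden constants are absolute. We note two consequences.
\begin{itemize}
\item Separating recursively shows that $K_h$-minor-free graphs have treewidth, pathwidth and treedepth $O(h\sqrt n)$.
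\item Call $G$ an $\alpha$-expander, for $\alpha\le1$, if every set $S$ of at most $n/2$ vertices has at least $\alpha|S|$ neighbors outside $S$. Its balanced separators have size at least $\alpha n/4$. So every $\alpha$-expander has a clique minor of order $\Omega(\alpha\sqrt n)$, whatever its degrees.
\end{itemize}

\subsection{Vertex weights and other excluded minors}

Let $H$ be a graph with $h\ge 2$ vertices, $e$ edges and no isolated vertices. With logarithms in base 2, put
\[
 \Phi=\Phi(H)=e\log(2h^2/e).
\]
Thus $\Phi(K_h)=\Theta(h^2)$. A \textbf{model} of $H$ in $G$ consists of disjoint connected \textbf{branch sets} $B_a\subseteq V$, for $a\in V(H)$, with an edge between $B_a$ and $B_b$ whenever $ab\in E(H)$.

\begin{theorem}\label{thm:general}
There is a Las Vegas algorithm that, given $G$, $H$ and polynomially-bounded positive integer vertex weights $w$, finds either a model of $H$ in $G$ or a balanced separator $X$ with $w(X)=O(\sqrt{\Phi}\,\|w\|_2)$. Its expected running time is $h^{O(1)}nm\polylog(n)$.
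\end{theorem}

The case $H=K_h$ with unit weights is the existence part of Theorem~\ref{thm:main}. Using the degrees as weights gives edge separators of size $O(h(\sum_x\deg(x)^2)^{1/2})$ in $K_h$-minor-free graphs.

Theorem~\ref{thm:general} also shows that an $\alpha$-expander contains as a minor every $H$ with $\Phi(H)\le c\alpha^2n$, for some constant $c>0$. For constant $\alpha$ this covers all $H$ with up to $\Omega(n/\log n)$ edges, which is a theorem of Krivelevich and Nenadov (see~\cite{Kri}). The logarithm in $\Phi$ cannot be omitted: a cubic expander has only $2^{O(n)}$ minors, while there are $2^{\Omega(e\log e)}$ graphs with $e$ edges.

\subsection{History}

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|llccl|}
\hline
\textbf{Separator Size}&\textbf{Running Time}&\textbf{Year}&\textbf{Ref}&\textbf{Notes}\\
\hline
$O(h^{3/2}\sqrt n)$&$h^{O(1)}n^{3/2}$&1990&\cite{AST}&\\
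$O(h\sqrt{n\log n})$&$h^{O(1)}n^{3/2}\polylog(n)$&1994&\cite{PRS}&\\
$O(h\sqrt n+f(h))$&$g(h)\,n^{1+\varepsilon}$&2010&\cite{KR}&$f,g$ grow extremely fast.\\
$O(h\sqrt{n\log n})$&$h^{O(1)}n^{5/4+\varepsilon}$&2011&\cite{WN}&\\
$h\polylog(h)\sqrt n$&polynomial&2025&\cite{SJ}&\\
$h^{O(1)}\sqrt n$&$h^{O(1)}n$&2025&\cite{BKLLM}&\\
$O(h\sqrt{n\log h})$&polynomial&2026&\cite{Le}&\\
\hline
$O(h\sqrt n)$&$h^{O(1)}n\polylog(n)$&\multicolumn{2}{c}{This paper}&Optimal size.\\
\hline
\end{tabular}
\caption{Balanced separators in $K_h$-minor-free graphs.}\label{tab}
\end{table}

The results in Table~\ref{tab} use three methods. The first grows a clique minor one branch set at a time and extracts a separator when it gets stuck. It was introduced in~\cite{AST}. Plotkin, Rao and Smith~\cite{PRS} combined it with ball growing, Wulff-Nilsen~\cite{WN} made that version faster, and Le~\cite{Le} combined it with low-diameter decompositions.

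The second method is the graph minor structure theorem, used in the extended abstract~\cite{KR}. It is the source of the functions $f$ and $g$.

The third method turns a multicommodity flow of low congestion into a minor, following Biswal, Lee and Rao~\cite{BLR}. It underlies the bound of Spalding-Jamieson~\cite{SJ}. A related reweighting scheme gives the linear-time algorithm of Bonnet, Korhonen, Le, Li and Masa\v r\'ik~\cite{BKLLM}.

\subsection{Technical Overview}

We describe the unweighted case with $H=K_h$, and put $L=\sqrt n/h$.

\myparagraph{Growing a minor}
Our outer loop follows~\cite{AST,PRS,Le}. It keeps fewer than $h$ branch sets and a large remaining set $C$. Each branch set touches $C$ only through a \emph{guard} of $O(\sqrt n)$ vertices. As in~\cite{PRS}, we cut off subsets of $C$ whose expansion is below $1/L$, at a total cost of $n/L$. As in~\cite{AST}, we move a guard forward whenever a breadth-first layer ahead of it is small. When neither step applies, $G[C]$ has expansion $1/L$, and each branch set has $n/h$ vertices of $C$ within distance $O(L)$.

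The next branch set must reach all of these neighborhoods. Joining them to one vertex by shortest paths takes $O(hL\log h)$ vertices, which leads to the bound $O(h\sqrt{n\log h})$ after adjusting $L$. The conjecture requires a tree with $O(hL)$ vertices. In graphs with a constant spectral gap, Krivelevich and Nenadov~\cite{KN} obtain connected hitting sets from random walks. We only have vertex expansion, and converting it to a spectral gap loses too much.

\myparagraph{Technical contribution \#1: merging trees}
Suppose that half of the vertices $x$ lie on a tree of size $O(kL)$ that meets $k$ of the target sets, with index set $I_x$. We show that a constant fraction of these trees have a second tree within distance $O(L\sqrt k/\eta^2)$ that shares at most $\eta k$ targets with them. Merging the two nearly doubles $k$. The connecting path is much shorter than the trees, so the losses over all scales form a convergent series.

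To find the second tree, we give each target a random value in $[-1,1]$. Each vertex $x$ then selects the tree of largest total value, after a penalty proportional to its distance from $x$. The resulting maximum is a Lipschitz function of $x$, so expansion forces it to be nearly constant. On the other hand, if the tree selected by $x$ usually overlapped $I_x$, then the maximum would be correlated with the total value of $I_x$, which fluctuates by about $\sqrt k$ as $x$ varies. This use of a Lipschitz envelope is adapted from the lemma on Lipschitz approximation of Gaussian projections in~\cite{KS}. The square-root saving is analogous to that of Arora, Rao and Vazirani~\cite{ARV}.

\myparagraph{Technical contribution \#2: few rounds}
A round of the outer loop takes near-linear time, but may remove very few vertices from $C$. We show that a minor-free graph has either a very small balanced separator, or a connected set of $n/h^{O(1)}$ vertices with at most $\sqrt n$ neighbors. Adding such a set to a branch set in each round reduces the number of rounds to $h^{O(1)}$. This step uses the weighted form of our theorem and the algorithm of~\cite{BKLLM}.

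\section{Preliminaries}\label{sec:prelim}

We write $N(S)$ for the set of vertices outside $S$ with a neighbor in $S$, and $N[S]=S\cup N(S)$. Running times assume $m=\Omega(n)$, and count arithmetic operations and uniform real samples at unit cost. For positive vertex weights $w$, the \textbf{volume} of a set is $\vol(S)=\sum_{x\in S}w(x)^2$.

In this section and in Section~\ref{sec:oracle}, the graph is connected and $0<w(x)\le1$ for all $x$. The \textbf{measure} of $S$ is $\mu(S)=\vol(S)/\vol(V)$. An edge $xy$ has length $(w(x)+w(y))/4$, and $d$ is the shortest-path metric. We write $A^s=\{x:d(x,A)\le s\}$. Note that
\begin{equation}\label{eq:weight}
 \text{a connected subgraph of total length $\ell$ has vertex weight at most $4\ell+1$.}
\end{equation}

\begin{definition}
A nonempty set $S$ is \emph{sparse} if $\mu(S)\le1/2$ and $w(N(S))\le\vol(S)$.
\end{definition}

The next two statements are standard ball-growing arguments.

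\begin{lemma}\label{lem:layer}
Given a nonempty set $A$, we can find in $O(m\log n)$ time a set $S\supseteq A$ such that $N[S]\subseteq A^1$, every component of $G[S]$ meets $A$, and $w(N(S))\le\vol(A^1\setminus A)$.
\end{lemma}
\begin{proof}
Let $f=d(\cdot,A)$. For $\tau\in[1/4,3/4]$ let $S_\tau=\{x:f(x)+w(x)/4\le\tau\}$, which contains $A$. If $y$ precedes $x\in S_\tau$ on a shortest path from $A$, then $f(y)+w(y)/4=f(x)-w(x)/4$, so $y\in S_\tau$. Hence every component of $G[S_\tau]$ meets $A$.

If $x\in N(S_\tau)$, then $f(x)-w(x)/4\le\tau<f(x)+w(x)/4$. This implies $x\in A^1\setminus A$, and for a uniformly random $\tau$ it has probability at most $w(x)$. So $\E\,w(N(S_\tau))\le\vol(A^1\setminus A)$. We find the best $\tau$ by a sweep.
\end{proof}

\begin{corollary}\label{cor:growth}
Let $s\ge0$ be an integer, and consider the following statements.
\begin{enumerate}
\item[(a)] For a set $A$: either $\mu(A^s)\ge2^s\mu(A)$ or $\mu(A^s)>1/2$. In particular, $\mu(A)\ge2^{-s}$ implies $\mu(A^s)>1/2$.
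\item[(b)] For a set $R$ with $\mu(R)\ge1/2$: $\mu(V\setminus R^s)\le2^{-s-1}$.
\item[(c)] For a $1$-Lipschitz function $f$ with values in an interval of length $\Delta\ge1$: $\Var_\mu f\le7$.
\end{enumerate}
Given an instance for which (a), (b) or (c) fails, we can find a sparse set in $O(m\log n)$ time. Its measure is at least $\mu(A)$, $2^{-s-1}$ or $1/(4\Delta^2)$, respectively.
\end{corollary}
\begin{proof}
If (a) fails, then some $j<s$ has $\mu(A^{j+1})<2\mu(A^j)$ and $\mu(A^{j+1})\le1/2$. Since $(A^j)^1\subseteq A^{j+1}$, Lemma~\ref{lem:layer} applied to $A^j$ gives a sparse set containing $A$.

Statement (b) follows from (a) for $A=V\setminus R^s$, because $A^s$ is disjoint from $R$.

For (c), let $M$ be a median of $f$ and let $s_0=\lceil2\log \Delta\rceil$. Suppose that (b) holds for the sets $\{f\le M\}$ and $\{f\ge M\}$ and all $s\le s_0$. Then $\mu\{|f-M|>s\}\le2^{-s}$ for these $s$, and
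\[
 \E_\mu(f-M)^2\le\sum_{s\ge0}(2s+1)2^{-s}+\Delta^22^{-s_0}\le7.
\]
Finally, $2^{-s_0-1}\ge1/(4\Delta^2)$.
\end{proof}

\section{Growing a minor}\label{sec:outer}

Let $\psi(r)=r\log(4h/r)$. This function is increasing and concave on $(0,h]$, so
\begin{equation}\label{eq:psi}
 \sum_{a\in V(H)}\psi(\deg a)\le h\,\psi(2e/h)=2\Phi.
\end{equation}
New branch sets are produced by a procedure {\sc Oracle} with the following specification.

\medskip\noindent
\fbox{\parbox{\dimexpr\textwidth-8pt}{
{\bf Input}: a connected graph with vertex weights in $(0,1]$, and sets $U_1,\dots,U_q$ with $1\le q\le h$ and $\mu(U_i)\ge1/h$ for all $i$.

{\bf Output}: either\\
(i) a connected subgraph of length $O(\psi(q))$ that meets every $U_i$; or\\
(ii) a sparse set.}}
\medskip

\begin{theorem}\label{thm:oracle}
{\sc Oracle} has a Las Vegas implementation with expected running time $h^{O(1)}m\log n$.
\end{theorem}

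We prove this in Section~\ref{sec:oracle}. Here we use it to find separators that are balanced with respect to volume.

\begin{proposition}\label{prop:volume}
Given $H$ and a graph $G$ with positive vertex weights, we can find in expected time $h^{O(1)}nm\log n$ either a model of $H$, or a set $X$ with $w(X)=O(\sqrt{\Phi\vol(V)})$ such that every component of $G-X$ has volume at most $\vol(V)/2$.
\end{proposition}
\begin{proof}
Scale the weights so that $\vol(V)=\Phi$. The goal becomes $w(X)=O(\Phi)$.

We maintain sets $C,Z\subseteq V$ and $D\subseteq V(H)$. Each $a\in D$ has a branch set $B_a$ and a \emph{guard} $X_a\subseteq B_a$. Let $A_a=N(B_a)\cap C$. Distances, balls and the measure $\mu$ are taken in $G[C]$, and $N_C$ denotes neighborhoods in $G[C]$. Algorithm~\ref{alg} uses three operations.
\begin{itemize}
\item ${\tt Trim}(S)$ adds $N_C(S)$ to $Z$ and removes $N_C[S]$ from $C$.
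\item ${\tt Advance}(a,S)$ sets $X_a=N_C(S)$ and moves $N_C[S]$ from $C$ to $B_a$.
\item ${\tt Add}(a,T)$ adds $a$ to $D$, sets $B_a=X_a=T$ and removes $T$ from $C$.
\end{itemize}

\begin{algorithm}[ht]
\DontPrintSemicolon
set $Z=\{x:w(x)>1\}$, $C=V\setminus Z$ and $D=\varnothing$\;
\While{$\vol(C)>\Phi/2$ and $D\ne V(H)$}{
 remove from $D$ every $a$ with $A_a=\varnothing$\;
 \uIf{$G[C]$ is disconnected}{${\tt Trim}(S)$ for a component $S$ of least volume\;}
 \uElseIf{$\vol(A_a^1)<\Phi/h$ for some $a\in D$}{${\tt Advance}(a,S)$, where $S$ is given by Lemma~\ref{lem:layer} for $A_a$\;}
 \Else{
  pick $a\in V(H)\setminus D$; call {\sc Oracle} on $G[C]$ and the sets $A_b^1$ with $b\in D$, $ab\in E(H)$\;
  if it returns a sparse set $S$, then ${\tt Trim}(S)$\;
  otherwise join its subgraph to each of these $A_b$ by a path of length at most $1$, and ${\tt Add}(a,T)$ for the resulting vertex set $T$\;
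 }
}
\caption{Growing a model of $H$.}\label{alg}
\end{algorithm}

If the chosen $a$ has no neighbor in $D$, we skip the call and let $T$ be any single vertex of $C$. The calls are legal because $\vol(C)\le\Phi$. The following invariants hold.
\begin{enumerate}
\item[(I1)] The sets $B_a$ form a model of $H[D]$ that is disjoint from $C$.
\item[(I2)] $N(C)\subseteq Z\cup\bigcup_{a\in D}X_a$.
\item[(I3)] $w(Z)\le\vol(V\setminus C)$, and $w(X_a)\le\Phi/h+O(\psi(\deg a))$ for all $a\in D$.
\end{enumerate}
They hold initially, since $w(x)\le w(x)^2$ on $Z$. A discarded branch set has no neighbor in $C$, so its guard is not needed for (I2). Each ${\tt Trim}$ increases $w(Z)$ by at most $\vol(S)$. After ${\tt Advance}$, the set $B_a$ is connected because every component of $G[S]$ meets $A_a$. Its old guard has no neighbor left in $C$ because $A_a\subseteq S$, and its new guard has weight at most $\vol(A_a^1)<\Phi/h$. For ${\tt Add}$, the bound in (I3) follows from~\eqref{eq:weight}. By (I2), (I3) and~\eqref{eq:psi}, we always have $w(N(C))=O(\Phi)$.

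Every round shrinks $C$, so there are at most $n$ rounds. If $D=V(H)$ at the end, we return the model. If the loop never starts, we return $Z$. Otherwise, let $C'$ be the set $C$ before the last round. That round splits $C'$ as $S\sqcup Y\sqcup C$, where $Y=N_C(S)$ for ${\tt Trim}$ and ${\tt Advance}$, and $(S,Y)=(\varnothing,T)$ for ${\tt Add}$. In each case $w(Y)=O(\Phi)$, $\vol(S)\le\Phi/2$, and no edge joins $S$ to $C$. We return $X=N(C')\cup Y$. Every component of $G-X$ lies in $V\setminus C'$, in $S$ or in $C$, and each of these sets has volume at most $\Phi/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
While some component has more than $n/2$ vertices, apply Proposition~\ref{prop:volume} to it and delete the resulting set. The volume of the large component halves each time. So there are $O(\log n)$ steps, and their costs form a geometric series with sum $O(\sqrt\Phi\,\|w\|_2)$.
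\end{proof}

\section{Implementation of the oracle}\label{sec:oracle}

The procedures below test every instance of Corollary~\ref{cor:growth} that they rely on. If a test fails, they stop and return the resulting sparse set.

\subsection{Finding an almost disjoint set nearby}

\begin{lemma}\label{lem:merge}
Let $1\le k\le h$, $0<\eta\le1$ and $K=256\sqrt k/\eta^2$. Let $R$ and $R'$ be sets of measure at least $1/2$. Let $I_x$ (for $x\in R$) and $J_y$ (for $y\in R'$) be subsets of $\{1,\dots,h\}$ of size at most $k$. Suppose that
\begin{equation}\label{eq:rare}
 \mu\{x\in R:i\in I_x\}\le\eta^2/64\qquad\text{for every }i\in\textstyle\bigcup_yJ_y.
\end{equation}
In expected time $O(K^2hm\log n)$ we can find either a sparse set of measure $\Omega(1/K^2)$, or a set $X\subseteq R$ with $\mu(X)\ge1/16$ and, for each $x\in X$, a vertex $y\in R'$ with
\[
 d(x,y)\le3K\qquad\text{and}\qquad|I_x\cap J_y|\le\eta k.
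\]
\end{lemma}
\begin{proof}
Put $\lambda=k/K$ and $A=\{x\in R:d(x,R')\le1\}$. Corollary~\ref{cor:growth}(b) gives $\mu(A)\ge1/4$. For $u\in[-1,1]^h$ write $u(J)=\sum_{i\in J}u_i$, and define
\[
 F_u(x)=\max\Bigl\{-2k,\ \max_{y\in R'}\bigl(u(J_y)-\lambda d(x,y)\bigr)\Bigr\}.
\]
This function is $\lambda$-Lipschitz in $x$ and has values in $[-2k,k]$. Let $y_u(x)$ attain the inner maximum. Put $J_u(x)=J_{y_u(x)}$ if $F_u(x)>-2k$, and $J_u(x)=\varnothing$ otherwise. For $x\in A$ we have $F_u(x)\ge-k-\lambda>-2k$, and hence $d(x,y_u(x))\le3k/\lambda=3K$. Let
\[
 X_u=\{x\in A:|I_x\cap J_u(x)|\le\eta k\}.
\]

A \emph{trial} samples $u$ uniformly and computes $F_u$ and $y_u$ by one shortest-path computation. If $\mu(X_u)\ge1/16$, it returns $X_u$. If $\Var_\mu F_u>7\lambda^2$, it returns the sparse set given by Corollary~\ref{cor:growth}(c) for $F_u/\lambda$ and $\Delta=3K$. It suffices to show that one of these events occurs with probability at least $1/(9K^2)$.

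Assume that the second event has smaller probability than this. Since $\Var_\mu F_u\le9k^2=9K^2\lambda^2$ for every $u$, we get $\E_u\Var_\mu F_u\le8\lambda^2$. Define $Z_u(x)=u(I_x)$ for $x\in A$, and $Z_u(x)=0$ elsewhere. Then $\E_uZ_u(x)^2\le k/3$, so by Cauchy--Schwarz,
\begin{equation}\label{eq:cov}
 \E_u\Cov_\mu(Z_u,F_u)\le\sqrt{k/3}\cdot\sqrt8\,\lambda\le2\sqrt k\,\lambda=\frac{\eta^2k}{128}.
\end{equation}

We now bound the same covariance from below. As a function of $u$, the value $F_u(x)$ is a maximum of finitely many affine functions. For almost every $u$, its derivative in $u_i$ is the indicator of $i\in J_u(x)$. Put $\omega_i=(1-u_i^2)/2$. Integration by parts in $u_i$ gives
\begin{equation}\label{eq:parts}
 \E_u[u_iF_u(x)]=\E_u\bigl[\omega_i\cdot\mathbf 1\{i\in J_u(x)\}\bigr].
\end{equation}
We apply this identity to the two terms of the covariance.

\myparagraph{The product of the means}
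Let $p_i=\mu\{x\in A:i\in I_x\}$, so that $\E_\mu Z_u=\sum_ip_iu_i$. By~\eqref{eq:parts}, \eqref{eq:rare} and $\omega_i\le1/2$,
\begin{equation}\label{eq:product}
 \E_u\bigl[\E_\mu Z_u\cdot\E_\mu F_u\bigr]
 =\E_u\E_{x\sim\mu}\sum_{i\in J_u(x)}p_i\omega_i\le\frac{\eta^2k}{128}.
\end{equation}

\myparagraph{The mean of the product}
Fix $x\in A$, and write $z_+=\max\{z,0\}$. By~\eqref{eq:parts},
\[
 \E_u[Z_u(x)F_u(x)]=\E_u\sum_{i\in I_x\cap J_u(x)}\omega_i
 \ge\frac\eta2\,\E_u|I_x\cap J_u(x)|-\sum_{i\in I_x}\E_u\Bigl(\frac\eta2-\omega_i\Bigr)_+.
\]
The first term is at least $(\eta^2k/2)\Pr[x\notin X_u]$. We have $\omega_i\ge(1-|u_i|)/2$, and $1-|u_i|$ is uniform on $[0,1]$. So each term of the last sum is at most $\int_0^\eta\frac{\eta-z}2\,dz=\eta^2/4$. Therefore
\[
 \E_u[Z_u(x)F_u(x)]\ge\eta^2k\Bigl(\frac14-\frac12\Pr[x\in X_u]\Bigr).
\]
Averaging over $x$ and using $\mu(A)\ge1/4$, we obtain
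\begin{equation}\label{eq:diagonal}
 \E_u\E_\mu[Z_uF_u]\ge\eta^2k\Bigl(\frac1{16}-\frac12\E_u\mu(X_u)\Bigr).
\end{equation}

Together, \eqref{eq:cov}, \eqref{eq:product} and~\eqref{eq:diagonal} give $\E_u\mu(X_u)\ge3/32$. Hence $\mu(X_u)\ge1/16$ with probability at least $1/32\ge1/(9K^2)$.
\end{proof}

\subsection{Meeting a constant fraction of the sets}

\begin{lemma}\label{lem:partial}
There is a constant $\gamma\in(0,1)$ with the following property. Given $1\le r\le h$ sets $U_1,\dots,U_r$ of measure at least $1/h$, we can find in expected time $h^{O(1)}m\log n$ either a sparse set of measure at least $h^{-O(1)}$, or a set $R$ with $\mu(R)\ge1/2$ such that each $x\in R$ lies in a connected subgraph of length $O(\psi(r))$ meeting at least $\gamma r$ of the sets. The subgraph for a given $x$ can be listed within the same time bound.
\end{lemma}
\begin{proof}
First replace each $U_i$ by $U_i^s$, where $s=\lceil\log(h/r)\rceil$. By Corollary~\ref{cor:growth}(a), we now have $\mu(U_i)\ge1/(2r)$. At the end we reach the original sets by adding at most $r$ paths, of total length at most $rs\le\psi(r)$.

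For $I\subseteq\{1,\dots,r\}$, a \emph{$(k,c)$-family on $I$} consists of a set $R$ of \emph{roots} with $\mu(R)\ge1/2$ and, for each root $x$,
\begin{itemize}
\item a set $I_x\subseteq I$ of exactly $k$ indices, and
\item a connected subgraph of length at most $ck$ that contains $x$ and meets $U_i$ for all $i\in I_x$.
\end{itemize}
It suffices to construct a $(k,O(1))$-family with $k\ge\gamma r$.

Let $k_t=(3/2)^t$, and let $\gamma_0<1$ be a small constant. Let $t^*$ be the largest integer $t\ge0$ with $k_t\le\gamma_0r$, or $t^*=0$ if there is none. Then $k_{t^*}\ge\gamma r$ for $\gamma=2\gamma_0/3$. For $1\le t\le t^*$ put
\[
 \eta_t=\frac16\Bigl(k_t^{-1/6}+(k_t/r)^{1/3}\Bigr)\le\frac13,
 \qquad K_t=\frac{256\sqrt{k_t}}{\eta_t^2}=O(k_t^{5/6}).
\]
Note that $k_t/\eta_t^2\le36r(k_t/r)^{1/3}$. Summing geometric series, and taking $\gamma_0$ small enough, we get
\begin{equation}\label{eq:sums}
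 \sum_{t=1}^{t^*}\eta_t=O(1),\qquad
 \sum_{t=1}^{t^*}\frac{3K_t+4}{k_t}=O(1),\qquad
 \sum_{t=1}^{t^*}\frac{64k_t}{\eta_t^2}\le\frac r2.
\end{equation}
Define $c_0=3$ and $c_t=c_{t-1}/(1-\eta_t)+(3K_t+4)/k_t$. The first two bounds in~\eqref{eq:sums} give $c_{t^*}=O(1)$.

We describe a recursive procedure ${\tt Build}(t,I)$ that returns a $(k,c_t)$-family on $I$ for some $k\ge k_t$. The top call is ${\tt Build}(t^*,\{1,\dots,r\})$. A call at level $t$ removes at most $64k_t/\eta_t^2$ indices from $I$ before recursing. By the third bound in~\eqref{eq:sums}, every call therefore has $|I|\ge r/2$.

\myparagraph{Level $0$}
Let $\nu(x)$ be the number of $i\in I$ with $x\in U_i$. Then
\[
 \sum_{k\ge1}\mu\{\nu\ge k\}=\sum_{i\in I}\mu(U_i)\ge\frac14>\sum_{k\ge1}\frac1{8k^2}.
\]
So $\mu\{\nu\ge k\}\ge1/(8k^2)$ for some $k\in\{1,\dots,r\}$. By Corollary~\ref{cor:growth}(a), the vertices within distance $\lceil\log(8k^2)\rceil\le3k$ of this set have measure at least $1/2$. Their shortest paths to the set form a $(k,3)$-family.

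\myparagraph{Level $t\ge1$}
Call ${\tt Build}(t-1,I)$ to get a $(k',c_{t-1})$-family with roots $R$ and index sets $I_x$. If $k'\ge k_t$, return it. Otherwise, obtain $I'$ from $I$ by removing every $i$ with $\mu\{x\in R:i\in I_x\}>\eta_t^2/64$. These measures sum to at most $k'<k_t$, so at most $64k_t/\eta_t^2$ indices are removed. Call ${\tt Build}(t-1,I')$ to get a $(k'',c_{t-1})$-family with roots $R'$ and index sets $J_y$. If $k''\ge k_t$, return it.

In the remaining case, apply Lemma~\ref{lem:merge} with $k=k_t$ and $\eta=\eta_t$. Condition~\eqref{eq:rare} holds by the choice of $I'$. For each $x$ in the resulting set $X$, join the subgraph of $x$ to the subgraph of its partner $y$ by a shortest path. The union meets at least $k:=\lceil k'+k''-\eta_tk_t\rceil$ of the sets, and we record exactly $k$ of their indices. Since $k'+k''\ge\frac43k_t$, we have
\[
 k\ge k_t\qquad\text{and}\qquad k\ge(1-\eta_t)(k'+k'').
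\]
By Corollary~\ref{cor:growth}(a), $\mu(X^4)\ge1/2$. Take $X^4$ as the new set of roots, and join each root to a nearest vertex of $X$. Every resulting subgraph has length at most $c_{t-1}(k'+k'')+3K_t+4\le c_tk$, as required.

\medskip
There are fewer than $2^{t^*+1}\le2r^2$ calls. Each stores its index sets and $O(1)$ shortest-path forests, from which the subgraph of any root can be recovered. Since $K_t=O(h)$, the running time is as claimed, and every sparse set returned has measure $\Omega(1/h^2)$.
\end{proof}

\subsection{Wrap-up: proof of the oracle bound}\label{sec:wrap}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
For a nonempty set $I\subseteq\{1,\dots,q\}$ of size $r$, put $s_I=\lceil\log\binom qr\rceil+r=O(\psi(r))$.

An \emph{attempt} samples a vertex $v$ from $\mu$, sets $I=\{1,\dots,q\}$, and repeats the following until $I$ is empty.
\begin{enumerate}
\item Apply Lemma~\ref{lem:partial} to the sets $U_i$ with $i\in I$, obtaining a set $R_I$. Test Corollary~\ref{cor:growth}(b) for $R_I$ and $s_I$.
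\item If $d(v,R_I)>s_I$, abandon the attempt.
\item Add to the output a shortest path from $v$ to a nearest $x\in R_I$, and the subgraph of $x$. Remove from $I$ the indices of the sets that have been met.
\end{enumerate}
After $j$ iterations we have $|I|\le(1-\gamma)^jq$. A completed attempt thus gives a connected subgraph that meets every $U_i$ and has length
\[
 O\Bigl(\sum_{j\ge0}\psi\bigl((1-\gamma)^jq\bigr)\Bigr)
 =O\Bigl(\sum_{j\ge0}(1-\gamma)^j\bigl(\psi(q)+jq\bigr)\Bigr)=O(\psi(q)).
\]

The sets $I$ that occur depend on $v$, so we take a union bound over all of them. No set occurs twice in an attempt. We may therefore imagine that Lemma~\ref{lem:partial} has been run for every $I$ before $v$ is sampled. If $R_I$ passes its test, then $d(v,R_I)>s_I$ with probability at most $2^{-s_I-1}$. The attempt is abandoned with probability at most
\[
 \sum_I2^{-s_I-1}\le\sum_{r\ge1}2^{-r-1}=\frac12.
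\]
So the expected number of attempts is at most two.
\end{proof}

\section{Near-linear time}

In this section $G$ is unweighted and $K_h$-minor-free, and we may assume $h\ge3$. We use two known results about a $K_h$-minor-free graph with $n'$ vertices. It has $O(n'h\sqrt{\log h})$ edges~\cite{Kos,Tho}. Moreover, one can find in $h^{O(1)}n'$ time a set of $h^{O(1)}\sqrt{n'}$ vertices whose removal leaves components of at most $2n'/3$ vertices~\cite{BKLLM}.

Given some marked vertices, we can apply the second result repeatedly to the component that holds more than half of them. The sizes of these components decrease geometrically. Hence there is a number $\kappa=h^{O(1)}$, with $\kappa\ge1$, such that:
\begin{enumerate}
\item[(F1)] every minor of $G$ with $n'$ vertices has at most $\kappa n'$ edges;
\item[(F2)] in every subgraph of $G$ with $n'$ vertices, we can find in $O(\kappa n')$ time a set of at most $\kappa\sqrt{n'}$ vertices whose removal leaves at most half of the marked vertices in each component.
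\end{enumerate}

\subsection{Finding a large connected set with few neighbors}

For $Q\subseteq V$, consider the minor of $G$ obtained by contracting each component $P$ of $G-Q$ with $|N(P)|>\kappa$ and deleting the other components. Applying (F1) to it gives
\begin{equation}\label{eq:degrees}
 \sum_P\bigl(|N(P)|-\kappa\bigr)_+\le\kappa|Q|.
\end{equation}
The next lemma is the usual boundary-reduction step for divisions of a graph, as in~\cite{Fre}.

\begin{lemma}\label{lem:refine}
Suppose that every component of $G-Q$ has at most $\rho$ vertices, where $\rho\ge2\kappa|Q|$ and $\rho\ge1$. Let $\beta=12\kappa\sqrt\rho$. With at most $4\kappa|Q|/\beta$ applications of (F2), we can find $Q'\supseteq Q$ such that $|Q'|\le2\kappa|Q|$ and every component of $G-Q'$ has at most $\beta$ neighbors.
\end{lemma}
\begin{proof}
Start with $Q'=Q$. We maintain a partition of $V\setminus Q'$ into pairwise non-adjacent \emph{regions}, initially the components. The potential $\sum_P(|N(P)|-\beta/2)_+$, summed over the regions, starts at no more than $\kappa|Q|$ by~\eqref{eq:degrees}.

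While some region $P$ has $|N(P)|>\beta$, apply (F2) to $G[N[P]]$ with $N(P)$ marked. As long as $|Q'|\le\rho$, this gives a set $X$ with $|X|\le\kappa\sqrt{2\rho}\le\beta/8$. Add $X$ to $Q'$, and replace $P$ by its intersections with the components of $G[N[P]]-X$.

If the $i$-th component has $n_i$ marked vertices, then its region contributes at most $(n_i-3\beta/8)_+$ to the potential. If two or more of these terms are positive, their sum is at most $|N(P)|-3\beta/4$. Otherwise their sum is at most $|N(P)|/2-3\beta/8$. In both cases the potential drops by at least $\beta/4$. So there are at most $4\kappa|Q|/\beta$ steps, and they add at most $\kappa|Q|/2$ vertices. In particular, $|Q'|\le2\kappa|Q|\le\rho$ throughout.
\end{proof}

\begin{lemma}\label{lem:blob}
There is a constant $c$ such that, if $n\ge h^c$, we can find in expected time $h^{O(1)}n\polylog(n)$ either a balanced separator of size at most $\sqrt n$, or a connected set $P$ with
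\[
 n/h^{O(1)}\le|P|\le n/8\qquad\text{and}\qquad|N(P)|\le\sqrt n.
\]
\end{lemma}
\begin{proof}
We use a parameter $\varepsilon=h^{-O(1)}$, fixed below. We take $c$ large enough that both applications of Lemma~\ref{lem:refine} satisfy its lower bounds on $\rho$.

Let $\rho=n/(12\kappa)^2$. Use (F2) to halve components until each has at most $\rho$ vertices. This takes $h^{O(1)}$ steps. Then apply Lemma~\ref{lem:refine}. We obtain a set of $h^{O(1)}\sqrt n$ vertices whose removal leaves components with at most $n/8$ vertices and at most $\sqrt n$ neighbors. If one of them has at least $\varepsilon n$ vertices, return it.

Otherwise, apply Lemma~\ref{lem:refine} again with $\rho=\varepsilon n$. We obtain a set $Q$ such that every component of $G-Q$ has at most $\beta=12\kappa\sqrt{\varepsilon n}$ neighbors. Moreover, $|Q|\le h^{O(1)}\sqrt n$, with an exponent that does not depend on $\varepsilon$. We will find a balanced separator inside $Q$.

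\myparagraph{A small weighted minor}
Scan the components $P$ of $G-Q$. \emph{Keep} $P$ if $N(P)$ contains two vertices that are not both adjacent to any one component kept earlier. Using a table of all pairs in $Q$, the scan takes $h^{O(1)}n$ time, since $\sum_P|N(P)|^2\le4\kappa^2n+2\kappa\beta|Q|$ by~\eqref{eq:degrees}. Contracting each kept component into one vertex of its pair gives a minor on $Q$ with a distinct edge for each kept component. So by (F1), at most $\kappa|Q|$ components are kept.

Let $G'$ be the minor of $G$ obtained by contracting each kept component to a new vertex and deleting the other components. It has at most $2\kappa|Q|$ vertices and at most $2\kappa^2|Q|$ edges. Give weight $1$ to each vertex of $Q$, and weight $|N(P)|$ to the vertex representing $P$. Then
\[
 \vol(V(G'))\le|Q|+2\kappa^2\beta|Q|\le h^{O(1)}\sqrt\varepsilon\,n,
\]
again with an exponent that does not depend on $\varepsilon$.

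\myparagraph{Separating the minor}
For $X\subseteq V(G')$, obtain $\widehat X\subseteq Q$ by replacing each contracted component $P$ in $X$ with $N(P)$. Thus $|\widehat X|\le w(X)$. Suppose that two vertices of $Q\setminus\widehat X$ are adjacent to a common component of $G-Q$. Then they are adjacent to a common kept component, and it cannot belong to $X$. Hence any two vertices of $Q$ that are connected in $G-\widehat X$ are also connected in $G'-X$.

Start with $X=\varnothing$. Suppose that $G-\widehat X$ has a component with more than $n/2$ vertices. It contains vertices of $Q$, and these lie in a single component of $G'-X$. Apply Proposition~\ref{prop:volume} with $H=K_h$ to that component, add the resulting set to $X$, and repeat. The components of $G'-X$ that we treat are nested, and their volume halves each time. So the process ends after $O(\log n)$ steps, with a balanced separator $\widehat X$ of size $O(h\sqrt{\vol(V(G'))})$. For a suitable $\varepsilon=h^{-O(1)}$ this is at most $\sqrt n$. Each step takes expected time $h^{O(1)}|Q|^2\log n=h^{O(1)}n\log n$.
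\end{proof}

\subsection{Wrap-up: proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n<2h^c$, the algorithm of Theorem~\ref{thm:general} already runs in expected time $h^{O(1)}$. Otherwise, give every vertex the weight $\sqrt{\Phi/n}$, where $\Phi=\Phi(K_h)=\Theta(h^2)$. We may assume that $c$ is large enough for this weight to be at most $1$. A set of $\sqrt n$ vertices then has weight $O(h)$. We run Algorithm~\ref{alg} with three changes.

\myparagraph{Starting a round}
If all components of $G[C]$ have at most $n/2$ vertices, return $N(C)$. Otherwise replace $C$ by its largest component, and discard the branch sets with no neighbor in it. Apply Lemma~\ref{lem:blob} to $G[C]$. If it gives a separator $X$, return $N(C)\cup X$. Otherwise it gives a connected set $P$ with $\mu(P)\ge h^{-O(1)}$ and $w(N_C(P))=O(h)$. By Corollary~\ref{cor:growth}(a), any given set of measure at least $1/h$ is within distance $O(\log h)$ of $P$, unless we find a sparse set of measure at least $h^{-O(1)}$. Whenever a sparse set is found, we trim it and end the round.

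\myparagraph{Advancing a guard}
Suppose that $\vol(A_a^1)<\Phi/h$. Let $j\ge0$ be the largest integer with $\vol(A_a^{j+1})<\Phi/h$, and apply Lemma~\ref{lem:layer} to $A_a^j$. The resulting set $S$ contains $A_a$, every component of $G[S]$ meets $A_a$, and $w(N_C(S))\le\Phi/h$. The set $A_a^{j+2}$ has measure at least $1/h$. All of its vertices are within distance $3$ of $S$, since edges have length at most $1/2$. So there is a path of length $O(\log h)$ from $S$ to $P$; let $T$ be its vertex set. Move $N_C[S]\cup T\cup N_C[P]$ from $C$ to $B_a$, and let the new guard be $N_C(S)\cup T\cup N_C(P)$.

\myparagraph{Adding a branch set}
Run the loop of Section~\ref{sec:wrap} without the vertex $v$ and without the tests that involve $s_I$. In each iteration, choose $x\in R_I$ nearest to $P$ and join it to $P$ by a shortest path. There are $O(\log h)$ iterations, so these paths have total length $O(\log^2h)=O(h)$. Add the paths to the sets $A_b$ as before, and let $T$ be the set of all vertices used. Then $w(T)=O(h)$ and $T\cup P$ is connected. The new branch set is $T\cup N_C[P]$, with guard $T\cup N_C(P)$.

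\medskip
Invariants (I1)--(I3) are preserved, and every guard has weight $O(h)$. When a guard advances or a branch set is added, the removed vertices outside the new guard have no neighbor in the new set $C$, and there are at most $n/h+n/8\le n/2$ of them. The last round is therefore handled as in Proposition~\ref{prop:volume}, with $Y$ the new guard or the trimmed boundary. We obtain a balanced separator of weight $O(\Phi)$, that is, with $O(\sqrt{\Phi n})=O(h\sqrt n)$ vertices.

Every round that does not return a separator removes from $C$ either the set $P$ or a sparse set of measure at least $h^{-O(1)}$. So there are $h^{O(1)}$ rounds. Since $m\le\kappa n$, each takes expected time $h^{O(1)}n\polylog(n)$.
\end{proof}

\end{document}
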